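\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\Ccal{{\mathcal C}}
\def\Ecal{{\mathcal E}}
\def\Mcal{{\mathcal M}}
\def\Vcal{{\mathcal V}}
\def\alie{{\mathfrak a}}
\def\flie{{\mathfrak f}}
\def\glie{{\mathfrak g}}
\def\slie{{\mathfrak s}}
\def\one{{\mathbf 1}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand\eps{\varepsilon}
\newcommand\ad{\operatorname{ad}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\inj{\operatorname{Inj}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SU{\operatorname{SU}}
\newcommand\wid{\operatorname{wd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
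\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Monodromy and Hodge level of conformal blocks]{The monodromy and the Hodge level of conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the monodromy group of the conformal blocks of any modular category is either always virtually abelian or has a classical factor whose rank grows exponentially with the genus, and likewise for braid groups. We deduce that conformal blocks with infinite monodromy can only be obtained from varieties whose dimension grows at least linearly.
\end{abstract}
\maketitle

\section*{Introduction}
A modular category $\Ccal$ determines for every genus $g$ a space of conformal blocks $\Vcal_g$ with a projective action of the mapping class group. So $\End\Vcal_g$ is a local system on the moduli stack $\Mcal_g$. In genus zero less is needed: an object $X$ of a ribbon fusion category gives an action of the braid group $B_n$ on $X^{\otimes n}$. The basic examples come from a simple Lie algebra and a level, and these actions are then the monodromy of the WZW connection and of the Knizhnik-Zamolodchikov connection \cite{BK}.

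One expects such local systems to come from algebraic geometry. For a Lie algebra in genus zero this is the subject of \cite{SV}, \cite{ramadas}, \cite{belkale} and \cite{BFM}. For higher genus, Looijenga \cite{looijenga} maps the WZW blocks to the cohomology of the space $\inj_N(C\smallsetminus P)$ of $N$-point configurations on a punctured curve. He proposes that the WZW connection becomes a Gau\ss-Manin connection after a twist of the coefficients, and that in the end everything should be expressible through the De Rham theory of the fundamental groupoid of the curve.

Which descriptions of this kind are possible depends on the algebraic monodromy group, and that group has been determined only for special families. Freedman-Larsen-Wang \cite{FLW} proved density for the Jones representations, Larsen-Rowell-Wang \cite{LRW} treated representations of BMW type, and Larsen-Wang \cite{LW} the $\mathrm{SO}(3)$-theory at prime level in higher genus. Those proofs rest on explicit eigenvalues, dimensions and branching rules. They have led to the expectation that monodromy is either finite or very large (see \cite{NR}), but we know of no result of that kind for a general category.

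Our first main result, Theorem \ref{thm:big}, provides one. It says that for \emph{every} modular category, either the monodromy is virtually abelian in every genus, or there is a $c>0$ such that for all large $g$ the monodromy Lie algebra of $\Vcal_g$ has a simple factor
\[
\mathfrak{sl}(W),\quad \mathfrak{so}(W)\quad\text{or}\quad \mathfrak{sp}(W)\qquad\text{with}\qquad \dim W\ge e^{cg},
\]
which acts on $\Vcal_g$ through tensors of bounded degree in $W$. In particular, the monodromy group induces the full special linear group on a subspace of exponential dimension. The same holds for the braid group actions of every ribbon fusion category, with $n$ in place of $g$.

The second, Theorem \ref{thm:hodge}, draws the consequence for geometry. If the projective monodromy is infinite, then for large $g$ no tensor construction on the cohomology of families of varieties of dimension $\le c'g$ contains $\End\Vcal_g$, where $c'>0$ depends only on $\Ccal$. So conformal blocks do not come from curves or abelian varieties. Nor can they be extracted by linear algebra from the unipotent fundamental groupoids of the curve and its finite covers. The twist in Looijenga's proposal is therefore indispensable, and for twists with finite monodromy his number $N$ must grow linearly with the genus (Corollary \ref{cor:groupoid}).

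Both theorems come from one construction. An element of the monodromy Lie algebra of a small subsurface is a combination of colored graphs. We drag one edge through $m$ further copies of that subsurface and take a commutator in each of them. This inserts $m$ nonzero morphisms in the edge. As the edge has a \emph{simple} color, these are monomorphisms, and so the result is not zero. The Lie algebra thus contains an $m$-fold tensor product, and its dimension is multiplicative and its Hodge level additive in $m$.

We use Godfard's theorems that conformal blocks are semisimple and carry complex Hodge structures \cite{god1}, \cite{god2}; for a unitary category, Theorem \ref{thm:big} does not depend on them. The idea of reading an obstruction from the Hodge structure on a Lie algebra is due to Deligne \cite{delK3} and was developed by Schoen \cite{schoen}. The contrast between two-body and many-body terms is familiar from free fermion circuits \cite{TD}. We do not prove that conformal blocks are of geometric origin, nor that \emph{every} simple factor is large; Proposition \ref{prop:most} is what we can say about individual constituents.

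Section 1 introduces the monodromy Lie algebras and lists the results that we quote. Section 2 carries out the construction for braid groups and Section 3 for mapping class groups. Section 4 derives the size of the monodromy group and Section 5 is about Hodge theory.

\subsubsection*{Conventions and notation}
Categories are $\CC$-linear and we follow the terminology of \cite{EGNO}; in particular a modular category is semisimple. Associativity constraints are suppressed and $c_{a,b}$ is the braiding. Objects $a,b$ \emph{centralize} each other if $c_{b,a}c_{a,b}=1$. We write $d_a$ for the Frobenius-Perron dimension of $a$ and put $L:=\oplus_a a\otimes a^*$ and $\Delta:=d_L$, where $a$ runs over the isomorphism classes of simple objects. By a \emph{monodromy group} we mean the Zariski closure of the image of the monodromy.

\section{Monodromy Lie algebras}

\subsection{Genus zero}\label{subsect:zero}
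Let $X$ be a nonzero object of a ribbon fusion category $\Ccal$ and put
\[
A_n:=\End(X^{\otimes n})=\textstyle\bigoplus_a\End\big(\Hom(a,X^{\otimes n})\big).
\]
Let $\Gamma_n\subset A_n^\times$ be the image of $B_n$. Conjugation makes $A_n$ a local system on $\inj_n(\CC)$. We denote by $\glie_n\subset A_n$ the Lie algebra of the Zariski closure of $\Gamma_n$ and put $\slie_n:=[\glie_n,\glie_n]$. A \emph{cluster} of $h$ consecutive strands defines an embedding $A_h\hookrightarrow A_n$. It maps $\Gamma_h$ to $\Gamma_n$ and hence $\slie_h$ to $\slie_n$.

\subsection{Positive genus}\label{subsect:positive}
Now let $\Ccal$ be modular. We write $\Sigma_g$ for a closed oriented surface of genus $g$ and $\Sigma_{h,1}$ for one of genus $h$ with one boundary circle. Their spaces of conformal blocks are $\Vcal_h(a)=\Hom(a,L^{\otimes h})$, with $a$ the boundary color, and $\Vcal_g=\Vcal_g(\one)$. For $\Sigma=\Sigma_{h,1}$, let $A(\Sigma)$ be the skein algebra. It is spanned by the $\Ccal$-colored ribbon graphs in $\Sigma\times[0,1]$ modulo the relations that hold in a ball, and the product is stacking. We put $A(\Sigma_g):=\End\Vcal_g$. The following facts are standard (\cite{turaev}, \cite{BK}, \cite{kirillov}, \cite{roberts}).

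\begin{enumerate}
\item[(A1)] If disjoint arcs cut $\Sigma_{h,1}$ into a disk, then its skein module, also when colored end points on the boundary are prescribed, is the direct sum over the colorings of the arcs by simple objects of the resulting skein modules of the disk. The latter are morphism spaces of $\Ccal$.
\item[(A2)] We have $A(\Sigma_{h,1})=\oplus_a\End\Vcal_h(a)$. For an embedding $\Sigma_{h,1}\subset\Sigma_g$, this algebra acts on $\Vcal_g=\oplus_a\Vcal_h(a)\otimes\Vcal_{g-h}(a^*)$ through the first factors.
\item[(A3)] A simple closed curve, with framing $-1$ and the Kirby color, is an invertible element of the skein algebra. Up to a scalar it acts on conformal blocks as the Dehn twist along that curve.
\end{enumerate}
Since $L$ is self-dual and contains $\one$, the action in (A2) is faithful when $g\ge 2h$.

Let $\Gamma(\Sigma)\subset A(\Sigma)^\times$ be generated by the elements in (A3), let $\glie(\Sigma)$ be the Lie algebra of its Zariski closure and put $\slie(\Sigma):=[\glie(\Sigma),\glie(\Sigma)]$. An orientation preserving embedding $\Sigma\hookrightarrow\Sigma'$ induces an algebra homomorphism which maps $\Gamma(\Sigma)$ to $\Gamma(\Sigma')$ and hence $\slie(\Sigma)$ to $\slie(\Sigma')$.

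\subsection{Semisimplicity and Hodge structures}
The local systems of conformal blocks extend to proper smooth stacks of twisted stable curves, and over a boundary stratum they decompose according to the factorization rule.

\begin{theorem}[Godfard \cite{god1}, \cite{god2}]\label{thm:godfard}
The local systems of conformal blocks of a modular category, and those in genus zero of a ribbon fusion category, are semisimple. They underlie polarizable complex variations of Hodge structure on the proper stacks above, for which the factorization isomorphisms respect the Hodge decompositions.
\end{theorem}

So $\glie_n$ and $\glie(\Sigma)$ are reductive and $\slie_n$ and $\slie(\Sigma)$ are semisimple. The latter vanish precisely when $\Gamma_n$ resp.\ $\Gamma(\Sigma)$ is virtually abelian. The second sentence of the theorem will not be used before Section \ref{sect:hodge}.

\subsection{Linked ideals}
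Let $\slie$ and $\slie'$ be semisimple Lie algebras and $\slie^{\oplus m}\to\slie'$ a homomorphism. We write $x_i\in\slie'$ for the image of $x\in\slie$ placed in the $i$th summand. Every ideal of $\slie'$ is then an $\slie^{\oplus m}$-module.

\begin{definition}
Let $\alie$ be an ideal of $\slie$. A simple ideal of $\slie'$ is \emph{$m$-fold linked to $\alie$} if it contains an irreducible submodule $M_1\boxtimes\cdots\boxtimes M_m$ such that $\alie$ acts nontrivially on each $M_i$.
\end{definition}

Such an ideal has dimension at least $2^m$.

\begin{lemma}\label{lemma:linked}
If $\ad(x_1)\cdots\ad(x_m)$ is nonzero on $\slie'$ for some $x\in\alie$, then $\slie'$ has a simple ideal that is $m$-fold linked to $\alie$.
\end{lemma}
\begin{proof}
Decompose $\slie'$ into simple ideals and these into irreducible $\slie^{\oplus m}$-modules. The operator acts on a summand $M_1\boxtimes\cdots\boxtimes M_m$ as $x\otimes\cdots\otimes x$, and it is nonzero on one of them.
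\end{proof}

\begin{example}\label{ex:symplectic}
For the action of the mapping class group on $H^1(\Sigma_g)$ we have $\slie'=\operatorname{Sym}^2H^1(\Sigma_g)$, and the handles define $\mathfrak{sl}(2)^{\oplus g}\to\slie'$. A quadratic expression involves at most two handles, so there is no $3$-fold linking. The Lie algebra is the same for the exterior algebra of $H^1(\Sigma_g)$, although that space has exponential dimension. The next two sections show that a semisimple category cannot behave in this way.
\end{example}

\section{Threading a strand through many clusters}

We are in the situation of Subsection \ref{subsect:zero}. We fix $h\ge 2$ and put $Y:=X^{\otimes(h-1)}$ and $Z:=X\otimes Y$.

\subsection{Chains of morphisms}
Choose a decomposition $X^*\otimes X=\oplus_j a_j$ into simple objects. By duality, the projection $\tilde\alpha_j$ onto $a_j$ corresponds to a morphism $\alpha_j:X\to X\otimes a_j$. As $A_h\cong\Hom(Y^*\otimes X^*\otimes X\otimes Y,\one)$, every $e\in A_h$ is uniquely written
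\begin{equation}\label{eqn:split}
\textstyle e=\sum_j(1_X\otimes\beta_j)(\alpha_j\otimes 1_Y),\qquad \beta_j:a_j\otimes Y\to Y.
\end{equation}
We call $a_j$ a \emph{color of $e$} if $\beta_j\neq 0$. For a morphism $v:a\otimes Z\to Z\otimes a$, we denote by $v^{(m)}:a\otimes Z^{\otimes m}\to Z^{\otimes m}\otimes a$ its $m$-fold iterate.

\begin{lemma}\label{lemma:chain}
Let morphisms $v_j:a_j\otimes Z\to Z\otimes a_j$ be given and assume that for some $j$ both $v_j$ and $\beta_j$ are nonzero. Then for every $m$,
\begin{equation}\label{eqn:chain}
\textstyle\sum_j(1_{X\otimes Z^{\otimes m}}\otimes\beta_j)(1_X\otimes v_j^{(m)}\otimes 1_Y)(\alpha_j\otimes 1_{Z^{\otimes m}\otimes Y})
\end{equation}
is a nonzero endomorphism of $X\otimes Z^{\otimes m}\otimes Y$.
\end{lemma}
\begin{proof}
Duality turns \eqref{eqn:chain} into a morphism
\[
Y^*\otimes (Z^*)^{\otimes m}\otimes(X^*\otimes X)\otimes Z^{\otimes m}\otimes Y\to\one.
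\]
On the summand defined by $a_j\subset X^*\otimes X$ only the $j$th term contributes. That term is obtained by applying $m$ times the morphism $Z^*\otimes a_j\otimes Z\to a_j$ associated with $v_j$ and then the morphism $Y^*\otimes a_j\otimes Y\to\one$ associated with $\beta_j$. Both are nonzero with simple target, and so they are epimorphisms. The tensor product is exact, and hence the composite is an epimorphism onto $\one$.
\end{proof}

\subsection{Weaving}
We let an object $V$ cross $Z$ by passing under its first strand and over the others:
\[
w_V:=(1_X\otimes c_{V,Y})(c_{X,V}^{-1}\otimes 1_Y):V\otimes Z\to Z\otimes V.
\]
This is natural in $V$, and the hexagon identities give $w_{V\otimes V'}=(w_V\otimes 1)(1\otimes w_{V'})$. The iterates $w_V^{(m)}$ have the same two properties. For $x\in A_h$ we put
\[
\delta_xw_V:=(x\otimes 1_V)w_V-w_V(1_V\otimes x).
\]

\begin{lemma}\label{lemma:centralize}
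If $\delta_xw_a=0$, then $a$ centralizes every color of $x$.
\end{lemma}
\begin{proof}
Write $x$ as in \eqref{eqn:split} and put $\kappa_j:=c_{a_j,a}^{-1}-c_{a,a_j}$. Naturality of the braiding with respect to $\alpha_j$ in the first term of $\delta_xw_a$, and with respect to $\beta_j$ in the second, gives
\begin{gather*}
\textstyle\delta_xw_a=\sum_j(1_X\otimes\eta_j)(c_{X,a}^{-1}\otimes 1_{a_j\otimes Y})(1_a\otimes\alpha_j\otimes 1_Y),\\
\text{where}\quad\eta_j:=(\beta_j\otimes 1_a)(1_{a_j}\otimes c_{a,Y})(\kappa_j\otimes 1_Y).
\end{gather*}
Move the outgoing $X$ to the source by duality and braid the resulting $X^*$ past $a$. This invertible operation turns $\delta_xw_a$ into $\sum_j\eta_j(1_a\otimes\tilde\alpha_j\otimes 1_Y)$. So every $\eta_j$ vanishes. Next move the incoming $Y$ of $\eta_j$ to the target and braid $a$ over the resulting $Y^*$. This turns $\eta_j$ into $(\beta_j^\sharp\otimes 1_a)\kappa_j$, where $\beta_j^\sharp:a_j\to Y\otimes Y^*$ corresponds to $\beta_j$. If $a_j$ is a color of $x$, then $\beta_j^\sharp$ is a monomorphism and hence $\kappa_j=0$.
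\end{proof}

It remains to see that not all colors centralize each other. If they did, we would be in the situation of a finite gauge group.

\begin{lemma}\label{lemma:symmetric}
Let $\alie\subset A_h$ be a subspace invariant under conjugation by $B_h$, and let $S$ be the set of colors of its elements. If any two members of $S$, equal or not, centralize each other, then $B_h$ acts on $\alie$ through a finite group.
\end{lemma}
\begin{proof}
The fusion subcategory $\Ecal$ generated by $S$ is symmetric. The algebra $E:=X\otimes X^*$ acts on $X$. Its largest subobject $R$ that lies in $\Ecal$ is a subalgebra.

For $u\in\Hom(\one,E^{\otimes h})$ we define $\la u\ra\in A_h$ as follows: apply $u\otimes 1_{X^{\otimes h}}$, let the $i$th copy of $E$ (the $i$th \emph{leg}) pass over the first $i-1$ strands, and let it act on the $i$th strand. The map $u\mapsto\la u\ra$ is composed of braidings and dualities, and so is bijective. Suppose that the $i$th leg of $u$ lies in a simple subobject $b\subset E$. Conjugate $\la u\ra$ by the braid that moves the $i$th strand to the first position, passing under the others. In the result, the first strand is joined to the rest of the graph by that leg alone, so that its only color is $b^*$. Since $\alie$ is invariant and isotypical decompositions are direct, it follows that $\alie$ lies in the image of $\Hom(\one,R^{\otimes h})$.

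By Deligne's theorem \cite{deltens}, $\Ecal$ is the category of representations of a finite group $G$ on super vector spaces in which a given central element acts as the parity. So $R$ is a superalgebra with a $G$-action, and for $b,b'\in\Ecal$ we have
\[
\Hom(b\otimes X,b'\otimes X)=\Hom_G(b,b'\otimes R).
\]
The double braiding of $b$ with $X$ is natural in $b$ and is therefore given by a $G$-invariant (hence even) element $\sum_\gamma \gamma\otimes p_\gamma$ of $\CC[G]\otimes R$. It is also multiplicative in $b$, which means that the $p_\gamma$ are orthogonal idempotents with sum $1$. They are central, because the double braiding is natural with respect to the action $R\otimes X\to X$ and $b$ centralizes $R$. So $R=\oplus_\gamma R_\gamma$, where $R_\gamma:=p_\gamma R$, and $G$ permutes these summands by conjugating the indices.

Now conjugate $\la u\ra$ by a standard generator of $B_h$. This exchanges two adjacent legs and makes one of them encircle the strand to which the other is attached. So on these two factors of $R^{\otimes h}$ the generator acts by
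\[
r\otimes r'\mapsto\pm \gamma^{\eps}(r')\otimes r\qquad(r\in R_\gamma),
\]
where $\pm$ is the Koszul sign and $\eps=\pm1$ depends only on the orientation convention. Hence any braid acts on each homogeneous part of each $R_{\gamma_1}\otimes\cdots\otimes R_{\gamma_h}$ as an element of $G^h$ followed by a signed permutation of the factors. There are only finitely many such maps.
\end{proof}

\begin{proposition}\label{prop:braid}
Let $\alie\subset\slie_h$ be a nonzero $B_h$-invariant ideal. If $n\ge(m+1)h$, then there are $m$ disjoint clusters of $h$ strands with respect to which $\slie_n$ has a simple ideal that is $m$-fold linked to $\alie$.
\end{proposition}
\begin{proof}
The action of $B_h$ on $\alie$ has infinite image, since $\slie_h$ acts on $\alie$ nontrivially. By Lemma \ref{lemma:symmetric} there exist $e,x\in\alie$ and a color $a$ of $e$ which fails to centralize some color of $x$. Then $\delta_xw_a\neq0$ by Lemma \ref{lemma:centralize}.

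The isomorphism $\tau:=w_X^{(m)}\otimes 1_Y:X\otimes Z^{\otimes m}\otimes Y\to Z^{\otimes m}\otimes X\otimes Y$ is given by a braid, and so
\[
e':=\tau^{-1}(1_{Z^{\otimes m}}\otimes e)\,\tau\in\slie_{(m+1)h}.
\]
As $w^{(m)}$ is natural and multiplicative, we have
\[
(1\otimes\alpha_j)w_X^{(m)}=(w_X^{(m)}\otimes 1)(1\otimes w_{a_j}^{(m)})(\alpha_j\otimes 1).
\]
This shows that $e'$ is the expression \eqref{eqn:chain} with $v_j=w_{a_j}$. We take the $m$ copies of $Z$ as our clusters. Then $x_i$ commutes with every piece of that expression except the $i$th copy of $w_{a_j}$. So $\ad(x_1)\cdots\ad(x_m)e'$ is the expression \eqref{eqn:chain} with $v_j=\delta_xw_{a_j}$, which is nonzero by Lemma \ref{lemma:chain}. It remains nonzero in $A_n$, and Lemma \ref{lemma:linked} applies.
\end{proof}

\section{Threading a band through many handles}

In this section $\Ccal$ is modular. The argument is shorter here, because an element of the skein algebra is made of arcs alone.

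\begin{proposition}\label{prop:surface}
Let $D=\Sigma_{h,1}$ and let $\alie\subset\slie(D)$ be a nonzero ideal. Let $\Sigma$ be either $\Sigma_{(m+1)h,1}$ or $\Sigma_g$ with $g\ge 2(m+1)h$. Then $\Sigma$ contains $m$ disjoint copies of $D$ with respect to which $\slie(\Sigma)$ has a simple ideal that is $m$-fold linked to $\alie$.
\end{proposition}
\begin{proof}
Choose $x,e\in\alie$ with $[x,e]\neq0$. We view $D$ as a disk with $2h$ bands, and remove from the disk a small half disk $O$ at the boundary. The remainder $D'$ is a copy of $D$, and we take $x$ to be supported there. Let $I=O\cap D'$ and let $\gamma_1,\dots,\gamma_{2h}$ be disjoint oriented arcs in $D'$ with ends on $I$, where $\gamma_j$ runs once through the $j$th band. By (A1) we have
\[
\textstyle e=\sum_{\vec a}e_{\vec a},
\]
where $\vec a=(a_1,\dots,a_{2h})$ is a list of simple objects and $e_{\vec a}$ consists of the arcs $\gamma_j$ colored by $a_j$ and a single coupon $u_{\vec a}$ in $O$.

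Write $[\gamma,a]$ for the arc $\gamma$ colored by $a$, regarded as an element of the skein module of $D'$ with two end points on $I$. Let $\delta[\gamma,a]$ be $x$ stacked above it minus $x$ stacked below it. Put the arcs of $e_{\vec a}$ at distinct heights and lower $x$ past them one at a time. This writes $[x,e_{\vec a}]$ as a sum of $2h$ terms, of which the $j$th contains $\delta[\gamma_j,a_j]$ as one of its layers. Since $[x,e]\neq0$, we can fix $\vec a$ and $j$ such that
\[
u_{\vec a}\neq0\quad\text{and}\quad\delta[\gamma,a]\neq0,\qquad\text{where }\gamma:=\gamma_j,\ a:=a_j.
\]

Attach copies $D_1,\dots,D_m$ of $D'$ along $I$ to one side of the $j$th band of $D$. We choose the side so that the direction of the band leads from the initial point of $\gamma$ to its end point. The union is a surface $\Sigma=\Sigma_{(m+1)h,1}$. Let $\phi:D\hookrightarrow\Sigma$ be the embedding obtained from the inclusion by narrowing the $j$th band and letting it make a detour along $\gamma$ in each $D_i$. Then $\phi_*e\in\slie(\Sigma)$. Each term of $\phi_*e$ meets $D_i$ in a single colored copy of $\gamma$, and so
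\[
e'':=\ad(x_1)\cdots\ad(x_m)\phi_*e
\]
is obtained from $\phi_*e$ by applying $\delta$ to each of the $m$ detours.

By (A1), $\delta[\gamma,a]$ has a nonzero component for some coloring $\vec b$ of the bands of $D'$. This component is a morphism $\omega:a\to a\otimes B$ (or $a\to B\otimes a$, depending on the side), where $B$ is a tensor product of the $b_k$ and their duals. As $a$ is simple, $\omega$ is a monomorphism, and so is its $m$-fold iterate $a\to a\otimes B^{\otimes m}$. The cocores of the bands of $D,D_1,\dots,D_m$ cut $\Sigma$ into a disk. The component of $e''$ for the coloring $(\vec a,\vec b,\dots,\vec b)$ is the coupon $u_{\vec a}$ followed by this iterate on one of its legs. Hence it is nonzero, and so $e''\neq0$.

Finally, $A(\Sigma)\to\End\Vcal_g$ is injective for $g\ge 2(m+1)h$. Both cases now follow from Lemma \ref{lemma:linked}.
\end{proof}

\section{The size of the monodromy group}

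\subsection{Small representations of classical Lie algebras}
The following lemma is well known in substance.

\begin{lemma}\label{lemma:small}
Fix a positive integer $k$. Let $\flie$ be a classical simple Lie algebra with standard representation $W$, where $\dim W$ is large in terms of $k$. Let $M$ be a nontrivial irreducible $\flie$-module of dimension $\le(\dim W)^k$. Then $M$ occurs in $(W\oplus W^*)^{\otimes j}$ for some $j\le k^2$. Moreover, $M$ contains the standard representation (or its dual) of a subalgebra $\mathfrak{sl}(d)\subset\flie$ generated by root spaces, with $d\ge\frac13\dim W$.
\end{lemma}
\begin{proof}
Write the highest weight as $\lambda=\sum_{i=1}^r\lambda_i\eps_i$ in the usual coordinates, so that $r\ge(\dim W-1)/2$. We may assume that $r\ge3k+3$ and that $\binom{r-k}{k+1}$ and $2^{r-k-1}$ exceed $(\dim W)^k$.

Some value is taken by at least $r-k$ of the $\lambda_i$, for otherwise permuting the coordinates gives at least $\binom r{k+1}$ weights. In type $A$ we normalize this value to be $0$. In the other types it must be $0$, for otherwise even sign changes give at least $2^{r-k-1}$ weights. Let $J$ be the set of $j$ with $\lambda_j=0$. If $\lambda_1>k$, then subtracting roots $\eps_1-\eps_j$ one at a time shows that $\lambda-(k+1)\eps_1+\sum_{j\in J'}\eps_j$ is a weight for every subset $J'\subset J$ of $k+1$ elements. These are too many. So $\lambda_1\le k$, and likewise $\lambda_r\ge-k$. Hence $\sum_i|\lambda_i|\le k^2$, which gives the first assertion.

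A highest weight vector is killed by $\mathfrak{sl}(\CC^J)$. After dualizing we may assume that $\lambda_1>0$. The root vectors for $\eps_j-\eps_1$, $j\in J$, then map it to a basis of a standard representation of $\mathfrak{sl}(\CC^J)$.
\end{proof}

\subsection{The alternative}
We treat two situations at the same time.
\begin{description}
\item[(braids)] $X$ is a nonzero object of a ribbon fusion category. We put $V_\nu:=\oplus_a\Hom(a,X^{\otimes\nu})$ and let $G_\nu$ be the Zariski closure of $\Gamma_\nu$. If $\slie_h\neq0$, we put $\slie:=\slie_h$ and $m(\nu):=\lfloor\nu/h\rfloor-1$.
\item[(surfaces)] $\Ccal$ is a modular category. We put $V_\nu:=\Vcal_\nu$ and let $G_\nu$ be the Zariski closure of $\Gamma(\Sigma_\nu)$. If $\slie(\Sigma_{h,1})\neq0$, we put $\slie:=\slie(\Sigma_{h,1})$ and $m(\nu):=\lfloor\nu/2h\rfloor-1$.
\end{description}
Such an $h$ exists unless all the $G_\nu$ are virtually abelian; for surfaces this is because $\Gamma(\Sigma_{h,1})$ maps onto $\Gamma(\Sigma_h)$.

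\begin{theorem}\label{thm:big}
In either situation, assume that not every $G_\nu$ is virtually abelian, and fix $h$ as above. Then there is an integer $k$ such that for all large $\nu$ the Lie algebra of $G_\nu$ has a simple ideal $\flie$ with the following properties.
\begin{enumerate}
\item[(i)] $\flie$ is $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$, with $\dim W\ge 2^{m(\nu)/2}$.
\item[(ii)] Every irreducible $\flie$-submodule of $V_\nu$ occurs in $(W\oplus W^*)^{\otimes j}$ for some $j\le k^2$.
\item[(iii)] A subgroup of $G_\nu$ preserves a subspace $U\subset V_\nu$ of dimension $\ge\frac13\dim W$ and acts on it as $\SL(U)$. If the category is unitary, then we may take $U$ such that the ordinary closure of the image of the monodromy has a subgroup acting on $U$ as $\SU(U)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Propositions \ref{prop:braid} and \ref{prop:surface}, applied to $\alie=\slie$, give a simple ideal $\flie$ of dimension at least $2^{m(\nu)}$. For $m(\nu)\ge8$ this exceeds $248$, and so $\flie$ is classical. As $\dim\flie\le(\dim W)^2$, we get (i).

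The dimension of $V_\nu$ is at most $d_X^\nu$ resp.\ $\Delta^\nu$, and hence at most $(\dim W)^k$ for some $k$ independent of $\nu$. Since $\flie$ acts faithfully on $V_\nu$, Lemma \ref{lemma:small} gives (ii) and the first part of (iii). In the unitary case we scale the elements in (A3) so that they are unitary. The closure of the image is then a compact form of its Zariski closure, and we apply the lemma with a Cartan subalgebra coming from that compact form.
\end{proof}

\begin{example}
For $\mathfrak{sl}(2)$ at a level other than $1,2,4,8$ and $X$ the standard representation, we can take $h=3$, and \cite{FLW} gives the precise group. The point of the theorem is that for any category, a single braid group or surface whose image is not virtually abelian forces exponential growth.
\end{example}

\begin{remark}
One cannot ask for $j\le1$ in (ii). If we gauge the exchange symmetry of $\Ccal\boxtimes\Ccal$, then the conformal blocks of the resulting category contain the symmetric square of those of $\Ccal$.
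\end{remark}

\section{Hodge level and configuration spaces}\label{sect:hodge}

\subsection{The width of a simple ideal}
The \emph{width} $\wid$ of a semisimple operator with real eigenvalues is the largest eigenvalue minus the smallest. The width of a complex variation of Hodge structure is that of the \emph{grading operator} $\Theta$, which is multiplication by $p$ on the $(p,q)$-part of a fiber.

We endow the conformal blocks with the Hodge structures of Theorem \ref{thm:godfard}. By the theorem of the fixed part, $\Theta$ preserves the space of invariant tensors of the monodromy. A reductive group is the stabilizer of its invariant tensors, and so $\ad\Theta$ preserves the monodromy Lie algebra. Being a derivation, it also preserves each simple ideal $\flie$. Thus $\flie$ is a variation of Hodge structure over a finite cover of the base, and $\wid(\flie)$ is defined.

Let $\slie$ be $\slie_h$ or $\slie(\Sigma_{h,1})$, and let $\theta$ be the grading operator at some base point of the corresponding moduli space. Then $\ad\theta$ acts on $\slie$ as $\ad y$ for a unique $y\in\slie$. This element is semisimple and $\ad y$ has integer eigenvalues. We call a simple ideal of $\slie$ \emph{unbounded} if its stabilizer in $\Gamma_h$ resp.\ $\Gamma(\Sigma_{h,1})$ acts on it with unbounded image, and we denote the sum of the unbounded ideals by $\slie^u$. This is an invariant ideal. The component of $y$ in an unbounded ideal is nonzero, for otherwise that ideal is of type $(0,0)$ and its polarization is an invariant definite form.

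\begin{lemma}\label{lemma:width}
Let $\slie^{\oplus m}\to\slie'$ be defined by $m$ disjoint clusters or subsurfaces whose complement is a stable surface. If a simple ideal $\flie\subset\slie'$ contains the irreducible module $M_1\boxtimes\cdots\boxtimes M_m$, then $\wid(\flie)\ge\sum_i\wid(y|M_i)$. In particular, $\wid(\flie)\ge m$ if $\flie$ is $m$-fold linked to $\slie^u$.
\end{lemma}
\begin{proof}
Hodge numbers are constant, and so we may compute at a stable curve for which the boundaries of the $m$ pieces have been pinched and each piece has the complex structure of our base point. Since factorization respects Hodge structures, we there have $\Theta=\Theta_0+\sum_i\theta_i$, where $\Theta_0$ commutes with the algebras attached to the pieces. So $\ad(\Theta-\sum_iy_i)$ preserves $\flie$ and commutes with $\slie^{\oplus m}$. It has an eigenvector in the multiplicity space of $M_1\boxtimes\cdots\boxtimes M_m$. Hence the spectrum of $\ad\Theta$ on $\flie$ contains a translate of the spectrum of $\sum_iy_i$ on that module. This gives the inequality.

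If $\slie^u$ acts nontrivially on $M_i$, then so does $y$. Its eigenvalues on $M_i$ add up to zero and differ by integers, and so $\wid(y|M_i)\ge1$.
\end{proof}

\subsection{Local systems built from varieties of small dimension}

\begin{definition}
A local system on $\Mcal_g$ or $\inj_n(\CC)$ is \emph{built in dimension $d$} if there exist a smooth connected quasi-projective variety $S$ dominating the base, and finitely many smooth projective morphisms $f:\mathcal X\to S$ of relative dimension $\le d$, such that its pull-back to $S$ is a subquotient of a sum of tensor products of the $R^if_*\CC$ and their duals.
\end{definition}

This property is preserved by automorphisms of $\CC$. Since the first cohomology of an abelian variety embeds in that of a curve, anything that comes from abelian varieties is built in dimension $1$.

We return to the two situations of Theorem \ref{thm:big}.

\begin{lemma}\label{lemma:built}
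Let $U$ be a sub-local system of a local system of conformal blocks such that $\End U$ is built in dimension $d$.
\begin{enumerate}
\item[(i)] Every simple ideal $\flie$ of the monodromy Lie algebra that acts nontrivially on $U$ has width $\le2d$.
\item[(ii)] If a copy of $\slie$ acts nontrivially on $U$, then $\slie^u\neq0$ for some Galois conjugate of the category.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $\pi_1(S)$ in the fundamental group of the base has finite index. After passing to a finite cover of $S$, we may therefore assume that $\flie$ is an irreducible local system on $S$. Let $H$ be the sum of the $R^if_*\CC$. The monodromy group of $H$ maps onto that of $\End U$, and its Lie algebra lies in the sum of the $\End(R^if_*\CC)$. So $\flie$ is a constituent of some $\End(R^if_*\CC)$, which has width $\le2d$. According to Deligne (\cite{delfin}, Prop.\ 1.13), a polarizable complex variation on $S$ is a direct sum of irreducible variations tensored with constant ones, and an irreducible local system supports at most one such variation up to a shift. This proves (i).

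For (ii), let $\alie$ be a simple ideal of $\slie$ that acts nontrivially on $U$. Let $\Lambda\subset\pi_1(S)$ be the preimage of its stabilizer in the braid group or mapping class group of the piece in question. Then $\alie\subset\End U$ is an irreducible representation of $\Lambda$ with infinite image, and it is a subquotient of a representation that is defined over $\QQ$ and preserves a lattice. So it occurs in a $\QQ$-irreducible representation that preserves a lattice. The latter has infinite discrete image, and its complexification is a sum of Galois conjugates of $\alie$. One of these is therefore unbounded.
\end{proof}

In the next theorem, $\mathcal A_\nu$ stands for the local system $A_\nu$ on $\inj_\nu(\CC)$ resp.\ $\End\Vcal_\nu$ on $\Mcal_\nu$.

\begin{theorem}\label{thm:hodge}
Under the hypothesis of Theorem \ref{thm:big}, if $m(\nu)\ge1$ and $\mathcal A_\nu$ is built in dimension $d$, then
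\[
d\ge m(\nu)/2.
\]
Without that hypothesis, either every $\mathcal A_\nu$ has finite monodromy, or there is a $c>0$ such that for all large $\nu$, $\mathcal A_\nu$ is not built in any dimension $\le c\nu$.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma:built}(ii) we may replace the category by a Galois conjugate for which $\slie^u\neq0$. This affects neither $h$ nor $d$. Propositions \ref{prop:braid} and \ref{prop:surface}, applied to $\alie=\slie^u$, give a simple ideal that is $m(\nu)$-fold linked to $\slie^u$. Its width is at least $m(\nu)$ by Lemma \ref{lemma:width} and at most $2d$ by Lemma \ref{lemma:built}(i).

It remains to consider the case when every $G_\nu$ is virtually abelian. The monodromy group of a smooth projective family has a semisimple identity component (\cite{hodge2}, 4.2.9). So if $\mathcal A_\nu$ is built in some dimension, then its monodromy is finite. If this happens for infinitely many $\nu$, then restriction to clusters or subsurfaces shows that the monodromy is finite for all $\nu$.
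\end{proof}

\begin{corollary}\label{cor:groupoid}
Let $\Ccal$ be a modular category whose projective monodromy is infinite in some genus. There is a $c>0$ such that for all large $g$ the following holds for every family of pointed curves $(C,P)$ whose base dominates $\Mcal_g$.
\begin{enumerate}
\item[(i)] $\End\Vcal_g$ is not a subquotient of a tensor construction on local systems of the following kinds: truncations of the unipotent fundamental groupoids of finite covers of $C\smallsetminus P$, and cohomology with constant coefficients of configuration spaces of such covers.
\item[(ii)] If $\End\Vcal_g$ is a subquotient of a tensor construction on the cohomology of $\inj_N(C\smallsetminus P)$, with coefficients in local systems that have finite monodromy on the total space of the configuration bundle, then $N\ge cg$.
\end{enumerate}
\end{corollary}
\begin{proof}
As $\End\Vcal_g$ is semisimple, only the composition factors of these local systems matter. In (i) they are built in dimension $1$. For the fundamental groupoid this follows from the filtration by powers of the augmentation ideal, and for the configuration spaces from the spectral sequence of \cite{totaro} (see also \cite{looijenga}, \S2). In (ii) we have summands of the cohomology of finite \'etale covers of $\inj_N(C\smallsetminus P)$. After shrinking the base these have relative normal crossing compactifications, and the weight spectral sequence shows that the composition factors are built in dimension $N$.
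\end{proof}

A linear bound is the best that one can expect. It is the growth of the number of integration variables in \cite{SV}, and of the number of points in the homological model of De Renzi-Martel \cite{DM} for small quantum $\mathfrak{sl}(2)$.

\subsection{Individual constituents}
The representation $\Vcal_g$ may be reducible, and it may have trivial summands. But small summands account for very little of it.

\begin{proposition}\label{prop:most}
Let $\Ccal$ be modular with $\slie=\slie(\Sigma_{h,1})\neq0$, and fix $d$. Decompose $\Vcal_g$ into irreducible summands $U$. Those for which the monodromy group has no simple factor of dimension $>d$, or for which $\End U$ is built in dimension $d$, make up a fraction of $\dim\Vcal_g$ that decays exponentially in $g$.
\end{proposition}
\begin{proof}
For each of the two classes of summands we first find a surface $\Sigma'=\Sigma_{g',1}$ and a nonzero $z\in\slie(\Sigma')$ which kills all the summands in that class, for every embedding $\Sigma'\subset\Sigma_g$ with $g>g'$.

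For the first class we take $z$ in a simple ideal of dimension $>d$, which exists by Proposition \ref{prop:surface}. If $z$ acts nontrivially on $U$, then this ideal embeds in a simple factor of the monodromy Lie algebra of $U$.

For the second class, suppose first that $\slie^u=0$ for all Galois conjugates of $\Ccal$. Then any nonzero $z\in\slie$ will do, by Lemma \ref{lemma:built}(ii). Otherwise we pass to a conjugate with $\slie^u\neq0$ and take $z$ in a simple ideal of width $>2d$, which exists by Proposition \ref{prop:surface} and Lemma \ref{lemma:width}. By the case $m=1$ of that lemma, a simple ideal of $\slie(\Sigma_g)$ in which $z$ has a nonzero component also has width $>2d$. It kills $U$ by Lemma \ref{lemma:built}(i).

Now write $g=kg'+g_0$ with $0\le g_0<g'$ and choose $k$ disjoint copies of $\Sigma'$ in $\Sigma_g$. Let $K(a)\subset\Vcal_{g'}(a)$ be the kernel of $z$. We have $\sum_ad_a\dim\Vcal_{g'}(a)=\Delta^{g'}$ and hence $\sum_ad_a\dim K(a)\le\Delta^{g'}-1$. The conformal blocks of the complement with boundary colors $a_1^*,\dots,a_k^*$ have dimension at most $\Delta^{g_0}d_{a_1}\cdots d_{a_k}$. So by factorization, the common kernel of the $k$ copies of $z$ has dimension at most $\Delta^{g_0}(\Delta^{g'}-1)^k$. On the other hand, the Verlinde formula gives $\dim\Vcal_g\ge\Delta^{g-1}$.
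\end{proof}

\begin{question}
Is it true that for large $g$ \emph{every} simple ideal of $\slie(\Sigma_g)$ has exponential dimension? Do their standard representations come from a modular category?
\end{question}

\end{document}
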